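\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\with}{\,:\,}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\spdim}{spdim}
\DeclareMathOperator{\pdim}{pdim}

\begin{document}

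\title{Monomial ideals of large depth and Stanley depth two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq 1$ we construct a monomial ideal $I$ of Stanley depth $2$ such that $S/I$ is Cohen--Macaulay of dimension $d$ and has Stanley depth $d$. The value $2$ is best possible. This determines all pairs $(\depth I,\sdepth I)$ and all pairs $(\sdepth S/I,\sdepth I)$. In particular, Stanley's conjecture for ideals and the conjecture of Rauf and Herzog fail as badly as they can, and they do so for the same ideals. The main tool turns a quotient of two monomial ideals into an ideal, raising the depth by at least one and the Stanley depth by at most one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\KK$ be a field, $S$ a polynomial ring over $\KK$ and $I\subset S$ a nonzero proper monomial ideal. The Stanley depth of $I$ or $S/I$ measures how large the pieces can be made when the monomial basis is partitioned into shifted polynomial subrings; see \cite{H} for a survey. The usual depth satisfies $\depth I=\depth S/I+1$, and two lower bounds for $\sdepth I$ have been modeled on this identity:
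\begin{align}
\sdepth I&\geq \depth S/I+1, \tag{A}\label{A}\\
\sdepth I&\geq \sdepth S/I+1. \tag{B}\label{B}
\end{align}
The first is Stanley's conjecture \cite{St} in the case of ideals, as studied by Apel \cite{A}. The second was proposed by Rauf \cite{R}. Its weak form $\sdepth I\geq\sdepth S/I$ is raised in \cite{FH} and is Conjecture~64 in Herzog's survey \cite{H}.

Duval, Goeckner, Klivans and Martin \cite{DGKM} disproved Stanley's conjecture with a ring $S/I$ of depth $4$ and Stanley depth $3$. Their example does not decide \eqref{A} or \eqref{B}. Ichim, Katth\"an and Moyano-Fern\'andez showed that both inequalities depend only on the lcm-lattice of $I$, and list them as the two open parts of \cite[Conjecture~6.2]{lcm}. Inequality \eqref{A} holds for ideals with at most seven generators \cite{K}. Inequality \eqref{B} holds for complete intersections \cite{R} and for squarefree ideals in at most five variables \cite{KY}. Analogues of \eqref{B} fail for syzygies of general modules \cite{IKM2} and for the standard graded Hilbert depth \cite{BC}. We know of no published counterexample to \eqref{A} or \eqref{B}.

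Behind both conjectures lies the question of what $S/I$ says about the Stanley depth of $I$. It is easy to see that $\sdepth I\geq 2$ as soon as $S/I$ has positive depth or positive Stanley depth. We prove that these two invariants impose no other restriction.

\begin{thm}[Theorem \ref{thm:main}]
Let $d\geq 1$ and $s\geq 2$. There is a monomial ideal $I$ in some polynomial ring $S$ such that
\[ \dim S/I=\depth S/I=\sdepth S/I=d \qquad\text{and}\qquad \sdepth I=s. \]
\end{thm}

Thus no unbounded function of $\depth S/I$ and $\sdepth S/I$ is a lower bound for $\sdepth I$. This remains so for Cohen--Macaulay rings that satisfy Stanley's conjecture themselves. The ideals do not depend on the field.

The proof has two independent parts. The first is a transfer principle, Theorem~\ref{thm:transfer}. From monomial ideals $0\neq J'\subsetneq J$ it produces an ideal $I$ with
\[ \depth I\geq \depth J/J'+1 \qquad\text{and}\qquad \sdepth I\leq \sdepth J/J'+1. \]

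\begin{example}
Let $J$ be the unit ideal and $J'$ the Stanley--Reisner ideal from \cite{DGKM}. We obtain an ideal with $\depth I\geq 5$ and $\sdepth I\leq 4$, which already refutes \eqref{A}.
\end{example}

The second part, Theorem~\ref{thm:pair}, provides ideals $J'\subsetneq J$ in a polynomial ring $R$ such that $J/J'$ has Stanley depth one, while $R/J$ and $R/J'$ both have large depth and large Stanley depth.

Several earlier ideas are used. Gluing many copies of a module, so that the pigeonhole principle restricts every Stanley decomposition, is the method of \cite{DGKM}. There the copies share a quotient, whereas here they share a submodule. Our counting arguments develop Cimpoea\c{s}'s proof that high powers of the maximal ideal have Stanley depth one \cite{Ci}, and the Hilbert function method of Bruns, Krattenthaler and Uliczka \cite{BKU}. The final passage to Cohen--Macaulay rings uses the skeletons of Herzog, Soleyman Jahan and Zheng \cite{HSZ}.

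\section{Preliminaries}

\subsection{Convex sets and Stanley decompositions}
We identify monomials with their exponent vectors, and monomial ideals with \emph{upsets}, that is, subsets of $\NN^n$ that are closed under increasing coordinates. A \emph{convex set} is a difference $C=J\setminus J'$ of upsets $J'\subset J$. It is the monomial basis of the module $\KK[C]:=J/J'$, which depends only on $C$. By $\depth C$ we mean the depth of this module.

A \emph{cone} is the set of monomials in $u\KK[Z]$, where $u$ is a monomial, the \emph{apex}, and $Z$ is a set of variables. A \emph{Stanley decomposition} of $C$ is a partition into finitely many cones. The \emph{Stanley depth} $\sdepth C$ is the largest $s$ for which there is such a partition with $|Z|\geq s$ for all its cones. The empty set has infinite depth and Stanley depth.

We use the following standard facts.
\begin{enumerate}[label=(F\arabic*)]
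\item\label{F1} For an upset $W$ there is an exact sequence $0\to\KK[C\cap W]\to\KK[C]\to\KK[C\setminus W]\to 0$. Hence the depth of $C$ is at least the minimum of the depths of $C\cap W$ and $C\setminus W$, and likewise for the Stanley depth.
\item\label{F2} For convex sets in disjoint sets of variables, $\depth (C\times C')=\depth C+\depth C'$ and $\sdepth (C\times C')\geq\sdepth C+\sdepth C'$. Adjoining one free variable raises the Stanley depth by exactly one \cite[Lemma~3.6]{HVZ}.
\item\label{F3} A convex set has depth zero if and only if it has Stanley depth zero \cite{Ci}. In particular, both invariants are positive for nonzero ideals.
\item\label{F4} Suppose that the generators of $J$ and $J'$ lie in the box $B=\set{0,\dots,g}^n$. If $C\cap B$ has a partition into intervals whose upper ends each have at least $s$ coordinates equal to $g$, then $\sdepth C\geq s$ \cite[Theorem~2.1]{HVZ}.
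\end{enumerate}

\subsection{A lower bound}
The next statement follows by slicing along a variable, in the manner of Janet.

\begin{proposition}\label{prop:lower}
Let $I\subset S$ be a nonzero proper monomial ideal. If $\depth S/I\geq 1$, or equivalently $\sdepth S/I\geq 1$, then $\sdepth I\geq 2$.
\end{proposition}
\begin{proof}
Let $x$ be one of the variables. Let $I_j$ be the ideal of those monomials $u$ in the other variables with $ux^j\in I$, and put $I_{-1}=0$. The module $I/xI\cong\bigoplus_j I_j/I_{j-1}$ has depth $\depth I-1\geq 1$. By \ref{F3}, every nonzero summand has positive Stanley depth. Only finitely many summands are nonzero, and $I=\bigoplus_j (I_j/I_{j-1})\,x^j\KK[x]$ as a multigraded vector space. The claim follows.
\end{proof}

\section{From quotients to ideals}\label{sec:transfer}

This section is devoted to the transfer principle. Part (1) is stated in a stable form because we will later add generators of high degree.

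\begin{theorem}\label{thm:transfer}
Let $0\neq J'\subsetneq J$ be monomial ideals in $R=\KK[x_1,\dots,x_r]$. There are a polynomial ring $S$, a nonzero proper monomial ideal $I\subset S$ and an integer $D$ with the following properties.
\begin{enumerate}
\item Every monomial ideal $I^*\subset S$ that agrees with $I$ in degrees at most $D$ satisfies $\sdepth I^*\leq\sdepth J/J'+1$.
\item $\depth I\geq\depth J/J'+1$.
\item $\sdepth S/I\geq\min(\sdepth R/J,\ \sdepth R/J')$.
\end{enumerate}
\end{theorem}

We first describe the ideal. Put $C=J\setminus J'$ and $s=\sdepth C$. Choose a box $B=\set{0,\dots,g}^r$ containing the generators of $J$ and $J'$, and put $w=6|B|$ and $z=1-1/w$.

Consider the probability distribution on the monomials $a\in J'$ in which the probability of $a$ is proportional to $z^{\deg a}$. Let $\gamma>0$ be the least probability of a point of $J'\cap B$. Let $A^1,\dots,A^k$ be independent samples, set
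\[ p(j)=\Pr(\deg A^1+\dots+\deg A^{k-1}=j), \]
and choose $\theta$ such that $p(\theta)$ is maximal. The degree of $A^1$ has finite variance. By Chebyshev's inequality, $p(\theta)\geq c/\sqrt{k}$ for a constant $c>0$ that does not depend on $k$. We may therefore fix $k>r$ such that
\begin{equation}\label{eq:k}
k\,\gamma\, p(\theta)>2.
\end{equation}

Let $S$ be the tensor product of $k$ copies of $R$. Its monomials are the tuples $(a^1,\dots,a^k)$ with $a^h\in\NN^r$. Once an index $h$ is chosen, we write such a tuple as $(b,\pi)$ with $b=a^h$ and $\pi=(a^j)_{j\neq h}$. We call the variables of the $h$-th copy \emph{own} and the others \emph{foreign}. Let $T_h(j)$ be the set of all $\pi\in (J')^{k-1}$ of total degree $j$, and let $T_h=\bigcup_{j\geq\theta}T_h(j)$. Define
\[ I=(J')^k\ \cup\ \bigcup_{h=1}^k\set{(b,\pi)\with b\in C,\ \pi\in T_h}, \]
where powers denote Cartesian products. This is an upset. Every element of $I$ has all its components in $J$, and at most one component outside $J'$. In particular $I$ is proper. Put $D=\theta+rg$.

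\begin{proof}[Proof of Theorem \ref{thm:transfer}]
(1) Suppose that $I^*$ has a Stanley decomposition in which every cone has at least $s+2$ variables. Say that a cone has \emph{type $h$} if its apex lies in $I$ and the $h$-th component of the apex is not in $J'$. A cone has at most one type. We show that the random monomial $A=(A^1,\dots,A^k)$ lies in a cone of type $h$ with probability at least $\gamma p(\theta)/2$. Summing over $h$ then contradicts \eqref{eq:k}.

Fix $h$. Let $b\in C\cap B$ and $\pi\in T_h(\theta)$. The monomial $(b,\pi)$ lies in $I$ and has degree at most $D$, so it belongs to a cone $P(b,\pi)$ of the decomposition. The apex divides $(b,\pi)$, so it lies in $I$ and its own part is not in $J'$. Hence $P(b,\pi)$ has type $h$. Moreover, the foreign part of the apex has degree at least $\theta$, so it equals $\pi$.

Fix $b$ for the moment. By what we just saw, different $\pi$ give different cones. If $P(b,\pi)$ has two foreign variables, then it contains at least $w$ monomials $(b,\pi')$ with $\pi'\in T_h(\theta+w-1)$. The cardinality of $T_h(j)$ is proportional to $p(j)z^{-j}$. Thus the fraction of $\pi\in T_h(\theta)$ for which $P(b,\pi)$ has two foreign variables is at most
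\[ \frac{|T_h(\theta+w-1)|}{w\,|T_h(\theta)|}\leq\frac{z^{-(w-1)}}{w}<\frac{3}{w}=\frac{1}{2|B|}. \]
It follows that at least half of all $\pi\in T_h(\theta)$ have the following property: for every $b\in C\cap B$, the cone $P(b,\pi)$ has at least $s+1$ own variables.

Consider such a $\pi$. Each $P(b,\pi)$ meets $B\times\set{\pi}$ in an interval. This interval is contained in $J\times\set{\pi}$, and its upper end has at least $s+1$ own coordinates equal to $g$. If none of these intervals met $J'\times\set{\pi}$, they would partition $(C\cap B)\times\set{\pi}$, and \ref{F4} would give $\sdepth C\geq s+1$. So there is a $b'\in J'\cap B$ such that $(b',\pi)$ lies in a cone of type $h$.

All elements of $T_h(\theta)$ are equally likely as the foreign part of $A$, and their total probability is $p(\theta)$. Given the foreign part, $A^h$ equals $b'$ with probability at least $\gamma$. This gives the required bound.

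(2) The submodule $(J')^k$ has depth at least $k>r$ by \ref{F2} and \ref{F3}. The quotient of $I$ by it is the direct sum of the modules $\KK[C\times T_h]$. These have depth at least $\depth C+1$, since $T_h$ is a nonzero ideal. As $\depth C\leq r$, the claim follows from \ref{F1}.

(3) Sort the monomials outside $I$ by the first index $h$ with $a^h\notin J'$. The class of $h$ is the disjoint union of the two products
\[ (\NN^r\setminus J)\times T_h \quad\text{and}\quad (\NN^r\setminus J')\times\set{\pi\notin T_h\with a^j\in J'\text{ for all }j<h}. \]
All factors are convex, so \ref{F2} applies.
\end{proof}

\section{Quotients of Stanley depth one}\label{sec:pair}

Throughout this section $d\geq 1$ is fixed. Our aim is the following result.

\begin{theorem}\label{thm:pair}
There are monomial ideals $0\neq J'\subsetneq J$ in a polynomial ring $R$ such that $\sdepth J/J'\leq 1$, while the depth and the Stanley depth of $R/J$ and of $R/J'$ are all at least $d$.
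\end{theorem}

In Subsections \ref{ssec:inflation} and \ref{ssec:good} we reduce this to a problem about two upsets of $\NN^V$. These are defined in Subsection~\ref{ssec:construction} and examined in the last two subsections.

\subsection{Inflation}\label{ssec:inflation}
Let $V$ be a finite set, and let $\ve_v$ be the unit vectors of $\NN^V$. Let $R$ be the polynomial ring whose variables form disjoint blocks $X_v$, $v\in V$, of $d$ variables each. Write $\deg_v u$ for the degree of a monomial $u$ in the block $X_v$. For $\ell\in\NN$ and a convex set $C\subset\NN^V$, the \emph{inflation} of $C$ is the convex set
\[ C^{(\ell)}=\set{u \with (\max(\deg_v u-\ell,0))_{v\in V}\in C} \]
of monomials of $R$. Inflation takes upsets to upsets and commutes with intersections, differences and products.

\begin{lemma}\label{lem:limit}
Suppose that $\sdepth C^{(\ell)}\geq 2$ for all $\ell$. Then the indicator function of $C$ is a sum of functions $f_v$ and $f_{vw}$ from $\NN^V$ to $[0,1]$, indexed by the points and the unordered pairs of $V$, such that:
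\begin{enumerate}
\item $f_v(a)$ does not depend on $a_v$;
\item $f_{vw}(a)$ is nondecreasing in $a_v$ and in $a_w$, and for $a_v,a_w\geq 1$ the mixed difference
\[ f_{vw}(a)-f_{vw}(a-\ve_v)-f_{vw}(a-\ve_w)+f_{vw}(a-\ve_v-\ve_w) \]
is nonnegative.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M_\ell(a)$ be the set of monomials with $\deg_v u=\ell+a_v$ for all $v$. It is contained in $C^{(\ell)}$ if $a\in C$, and is disjoint from it otherwise. For fixed $a$ we have $|M_\ell(a)|/|M_\ell(0)|\to 1$ as $\ell\to\infty$.

Take a Stanley decomposition of $C^{(\ell)}$ in which every cone has at least two variables, and select two of them in each cone. Label the cone $v$ if both lie in $X_v$, and label it $vw$ if they lie in different blocks $X_v$ and $X_w$. For a label $\tau$, let $f^\ell_\tau(a)$ be the number of elements of $M_\ell(a)$ in cones labeled $\tau$, divided by $|M_\ell(0)|$. Along a suitable subsequence all these functions converge pointwise. The limits $f_\tau$ are nonnegative and add up to the indicator function of $C$.

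A cone $u\KK[Z]$ contains $\prod_v\nu_v(a_v)$ elements of $M_\ell(a)$, where $\nu_v$ is a shifted Hilbert function of $\KK[Z\cap X_v]$. If $|Z\cap X_v|\geq 1$, then $\nu_v$ is nondecreasing. This gives (2). If $|Z\cap X_v|\geq 2$, then $\nu_v$ is also convex. So $f_v$ is nondecreasing, convex and bounded as a function of $a_v\in\NN$, which gives (1).
\end{proof}

\subsection{Good sets}\label{ssec:good}
We need a way to certify large depth and large Stanley depth at the same time.

\begin{definition}
A convex set $C\subset\NN^V$ is a \emph{cylinder} in direction $v$ if membership in $C$ does not depend on the coordinate $a_v$. It is a \emph{brick} if it is a cylinder, or if it has the form $C'\times\prod_{v\in F}[\alpha_v,\infty)$ with $|F|\geq d$. The \emph{good} sets form the smallest class of convex sets that contains the bricks, and contains $C$ whenever it contains $C\cap W$ and $C\setminus W$ for some upset $W$. We refer to this last step as \emph{splitting along $W$}.
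\end{definition}

The empty set is good, and so is the product of a good set with any convex set.

\begin{lemma}\label{lem:good}
If $C$ is good, then $\depth C^{(\ell)}\geq d$ and $\sdepth C^{(\ell)}\geq d$ for all $\ell$.
\end{lemma}
\begin{proof}
The inflation of a cylinder has a factor $\KK[X_v]$. The inflation of any other brick has $d$ factors that are nonzero ideals. Now use \ref{F1}--\ref{F3}.
\end{proof}

Given an integer $T\geq 2$, we define the \emph{big set} and the \emph{zero set} of $a\in\NN^V$ by
\[ \beta(a)=\set{v\with a_v\geq T},\qquad \zeta(a)=\set{v\with a_v=0}. \]
A family $\HH$ of nonempty sets is \emph{$c$-sparse} if for every set $G$ there are at most $c$ points $v\notin G$ with $G\cup\set{v}\in\HH$. The next lemma is in the spirit of Engstr\"om's results on skeletons of independence complexes \cite{E}.

\begin{lemma}\label{lem:sparse}
For all $c$ and $m$ there is a number $N_0(c,m)$, independent of $T$, with the following property. Let $|V|\geq N_0(c,m)$, let $\HH$ be a $c$-sparse family of subsets of $V$ with at most $m$ elements each, and let $\alpha\in\set{0,1}^V$. Then
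\[ \set{a\in\NN^V\with a\geq\alpha,\ \beta(a)\text{ contains no member of }\HH} \]
is good.
\end{lemma}
\begin{proof}
We use induction on $m$. For $m=0$ the family is empty, and $N_0=d$ suffices.

Let $m\geq 1$. If $V$ is large, we can choose a subset $V'$ of size $N_0(2^dc,m-1)$ that contains no member of $\HH$. Indeed, if its points are chosen one at a time, then at most $2^{|V'|}c$ points are excluded in each step. Split along the upsets $\set{a_v\geq T}$ for all $v\notin V'$. On each resulting piece the set $F=\beta(a)\setminus V'$ is constant.

If $|F|\geq d$, the piece is a brick. If $F$ contains a member of $\HH$, the piece is empty. Otherwise it is the product of a box with the set defined in the same way on $V'$ by the family
\[ \set{H\setminus F\with H\in\HH,\ H\subset V'\cup F}. \]
This family is $2^dc$-sparse. Its members have at most $m-1$ elements, because each such $H$ meets $F$. So the induction hypothesis applies.
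\end{proof}

\subsection{The construction}\label{ssec:construction}
Let $V$ be a finite field of characteristic $3$. By a \emph{line} we mean an affine line over $\FF_3$ in $V$. Each pair $e=\set{i,j}$ of distinct points lies on a unique line $t(e)$, whose third point is $e^*=-i-j$.

\begin{lemma}\label{lem:design}
If $V$ is large enough, then every line $t$ can be enlarged to a set $B_t\subset V$ of size $3d+9$ such that:
\begin{enumerate}
\item $|B_t\cap B_{t'}|\leq 2$ for $t\neq t'$;
\item every pair lies in at most $(3d+9)^2$ of the sets $B_t$;
\item distinct pairs $e\subset B_t$ have distinct third points $e^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ generate $V$ over $\FF_3$, and put $\Lambda=\set{\xi^{3^j}\with 1\leq j\leq 3d+6}$. If $V$ is large, the monomials of degree at most two in the elements of $\Lambda$ are linearly independent over $\FF_3$. So in identities of degree at most two we may treat these elements as indeterminates. Put $\Omega=\FF_3\cup\Lambda$. For each line $t$ choose a map $\varphi_t(x)=u_tx+v_t$, with $u_t,v_t\in V$, such that $\varphi_t(\FF_3)=t$. Set $B_t=\varphi_t(\Omega)$.

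The map $\varphi_t$ is determined by the preimages of two points, which gives (2). Distinct pairs in $\Omega$ have distinct sums, which gives (3).

For (1), suppose that $\varphi_t$ and $\varphi_{t'}$ send triples $(x,y,z)$ and $(x',y',z')$ of distinct elements of $\Omega$ to the same triple. If both triples lie in $\FF_3$, then $t=t'$. Otherwise we may assume $z\in\Lambda$. We have
\[ (z-x)(y'-x')=(z'-x')(y-x), \]
and the polynomial $z-x$ does not divide $y-x$. Hence $z'-x'=c(z-x)$ and $y'-x'=c(y-x)$ for some $c\in\FF_3^\times$. In other words,
\[ x'-cx=y'-cy=z'-cz. \]
If this polynomial involved $z$, we would get $x'=y'=z$, which is impossible. So $z'=z$ and $c=1$, and the two triples coincide. Therefore $\varphi_t=\varphi_{t'}$ and $t=t'$.
\end{proof}

Put $c=(3d+9)^3$. Fix $V$ as in Lemma~\ref{lem:design}, of cardinality $N\geq N_0(c,3)+2$, and let $T=N^5$. For each line $t$, divide $B_t\setminus t$ into three sets $Y_e$ of size $d+2$, one for each pair $e\subset t$. The sets $e\cup\set{y}$ with $y\in Y_e$ are called \emph{forbidden triples}. They form a $c$-sparse family by Lemma~\ref{lem:design}(2). Part (1) of that lemma shows:
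\begin{equation}\label{eq:O}
\text{if } y'\in Y_{e'} \text{ and } e'\cup\set{y'}\subset t(e)\cup Y_e, \text{ then } e'=e.
\end{equation}

For each pair $e$ put $\sigma_e=V\setminus(Y_e\cup\set{e^*})$, a set containing $e$, and
\[ Q_e=\Big\{a\in\NN^V\with e\subset\beta(a),\ \sum_{v\in\sigma_e}a_v\geq 3T\Big\}. \]
We define two upsets $U'\subset U$ of $\NN^V$ by
\begin{align*}
U'&=\bigcup_e\set{a\in Q_e\with \beta(a)\cap Y_e\neq\emptyset},\\
U&=U'\ \cup\ \set{a\with\zeta(a)=\emptyset}\ \cup\ \bigcup_e\set{a\in Q_e\with\zeta(a)=\set{e^*}}.
\end{align*}

The idea is as follows. The points on the slanted face of $Q_e$ with $a_{e^*}=0$ are essentially forced to use the direction $e^*$. Their rays then block the cones with the two directions of $e$ that come from points with small positive coordinates. The directions in $Y_e$ are free just below this face, and this keeps the depth large.

\subsection{The obstruction}

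\begin{proposition}\label{prop:obstruction}
Let $C=U\setminus U'$. Then $\sdepth C^{(\ell)}\leq 1$ for some $\ell$.
\end{proposition}
\begin{proof}
Otherwise there are functions $f_v$ and $f_{vw}$ as in Lemma~\ref{lem:limit}. All of them vanish outside $C$. Put $L=N^4$, and let $b$ be a uniformly random point of $\set{1,\dots,L}^V$. Then $b\in C$. Setting one coordinate of $b$ to zero gives a point outside $U$, so $f_v(b)=0$ for all $v$. Hence
\begin{equation}\label{eq:one}
\sum_e \mathbb{E}\,f_e(b)=1.
\end{equation}

Fix a pair $e=\set{i,j}$. Let $b'$ agree with $b$ outside $e$, let $b'_i=T+b_i$, and choose $b'_j$ such that $\sum_{v\in\sigma_e}b'_v=3T$. Then $b'_j\geq 2T-NL=T$. So $b'\geq b$ and $\beta(b')=e$. Let $b''$ be obtained from $b'$ by setting the coordinate $e^*$ to zero. Then $b''\in C$. We examine the values of our functions at $b''$.

For $y\in Y_e$ we have $b''+T\ve_y\in U'$. So all functions whose index involves a point of $Y_e$ vanish at $b''$.

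For distinct $v,w\in\sigma_e$, the points $b''-\ve_v$, $b''-\ve_w$ and $b''-\ve_v-\ve_w$ have a zero coordinate and lie in no $Q_{e'}$. So they are not in $U$. Thus $f_v(b'')=0$, and $f_{vw}(b'')$ equals the mixed difference of $f_{vw}$ at $b''$.

Consider a plane obtained by fixing all coordinates except $v$ and $w$. The mixed differences of $f_{vw}$ are nonnegative. Their sum over the square $[1,x]^2$ in this plane telescopes to
\[ f_{vw}(x,x)-f_{vw}(x,0)-f_{vw}(0,x)+f_{vw}(0,0)\leq 1. \]
The point $b''$ is uniformly distributed on a set of size $L^{N-2}$, parametrized by the $b_u$ with $u\neq j,e^*$. This set meets at most $2L^{N-3}$ such planes. Indeed, if $j\in\set{v,w}$, the plane is determined by the $b_u$ with $u\neq v,w,e^*$. If not, it is determined by $b_v+b_w$ together with the $b_u$ with $u\neq v,w,j,e^*$. Therefore $\mathbb{E}\,f_{vw}(b'')\leq 2/L$ for all distinct $v,w\in\sigma_e$.

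Let $F$ be the sum of all functions whose index involves $e^*$. We have shown that $\mathbb{E}\,F(b'')\geq 1-N^2/L$. The function $F$ is nondecreasing in the coordinate $e^*$, and $f_e$ is not one of its summands. Hence
\[ f_e(b)\leq f_e(b')\leq 1-F(b')\leq 1-F(b''), \]
and so $\mathbb{E}\,f_e(b)\leq N^2/L=N^{-2}$. There are fewer than $N^2$ pairs, which contradicts \eqref{eq:one}.
\end{proof}

\subsection{The two complements}

\begin{proposition}\label{prop:complements}
The sets $\NN^V\setminus U'$ and $\NN^V\setminus U$ are good.
\end{proposition}
\begin{proof}
Let $\widehat U'\supset U'$ and $\widehat U\supset U$ be the upsets defined by the same formulas, with $Q_e$ replaced by $\set{a\with e\subset\beta(a)}$. Splitting along them, it suffices to show that the four sets
\[ \NN^V\setminus\widehat U',\qquad \NN^V\setminus\widehat U,\qquad \widehat U'\setminus U',\qquad \widehat U\setminus U \]
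are good.

\smallskip
\emph{The first two sets.} A point lies outside $\widehat U'$ if and only if its big set contains no forbidden triple. So the first set is good by Lemma~\ref{lem:sparse}.

Split the second set along the upsets $\set{a_v\geq 1}$, one after the other, and stop as soon as two zero coordinates have been found. There are two kinds of nonempty pieces. In the first kind, two specified coordinates are zero, some others are required to be positive, and $\beta(a)$ contains no forbidden triple. In the second kind, $\zeta(a)=\set{j}$ for a specified $j$, and $\beta(a)$ contains neither a forbidden triple nor a pair with third point $j$. The pairs with third point $j$ are pairwise disjoint, so adding them to the family of forbidden triples keeps it $c$-sparse. Lemma~\ref{lem:sparse}, applied to the remaining coordinates, shows that all pieces are good.

\smallskip
\emph{The sets $P_e$.} Put $P_e=\set{a\with e\subset\beta(a)}\setminus Q_e$. Membership in $P_e$ depends only on the coordinates in $\sigma_e$, and these take finitely many values on $P_e$. For $a\in P_e$ no point of $\sigma_e\setminus e$ is big, so
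\begin{equation}\label{eq:band}
\beta(a)\subset t(e)\cup Y_e.
\end{equation}
By \eqref{eq:O}, it follows that $P_e\cap U'=\emptyset$. Moreover, Lemma~\ref{lem:design}(1) and \eqref{eq:band} give:
\begin{equation}\label{eq:two}
\text{if } a\in P_e\cap P_{e'} \text{ and } e\neq e', \text{ then } \beta(a)=t(e)=t(e').
\end{equation}

\smallskip
\emph{The third set.} The set $\widehat U'\setminus U'$ is the union of the sets
\[ C_e=\set{a\in P_e\with\beta(a)\cap Y_e\neq\emptyset}. \]
They are disjoint by \eqref{eq:two}. Each of them is closed under going up inside $\widehat U'\setminus U'$, so they can be split off one at a time. Finally, $C_e$ is a cylinder in direction $e^*$.

\smallskip
\emph{The fourth set.} The set $\widehat U\setminus U$ is the union of the sets
\[ D_e=\set{a\in P_e\setminus U\with \beta(a)\cap Y_e\neq\emptyset\ \text{ or }\ \zeta(a)=\set{e^*}}. \]
Again they are disjoint by \eqref{eq:two}, and each is closed under going up inside $\widehat U\setminus U$. So it suffices to show that $D_e$ is good. Write $t=t(e)$. We claim that for $a\in P_e$,
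\begin{equation}\label{eq:inU}
a\in U\iff \zeta(a)=\emptyset,\ \text{ or }\ \zeta(a)=\set{e'^*}\text{ for a pair } e'\subset\beta(a),\ e'\not\subset t.
\end{equation}
Indeed, $a\notin U'$ and $a\notin Q_e$. The other two pairs in $t$ have their third point in $e$, where $a$ is nonzero. For a pair $e'\subset\beta(a)$ not contained in $t$, we have $a\in Q_{e'}$ by \eqref{eq:two}. This proves the claim. Note that such a pair $e'$ meets $Y_e$ by \eqref{eq:band}. Also $e'^*\notin B_t$, since otherwise $t(e')\subset B_t\cap B_{t(e')}$. Thus a point of $P_e$ with a zero coordinate in $B_t$ is never in $U$.

By finitely many splittings we may fix all coordinates in $\sigma_e$. Let $\zeta_0\subset\sigma_e$ be the set of those that are zero. Next split along the upset where all coordinates in $Y_e$ are positive. The part with a zero coordinate in $Y_e$ is cut out by the single further condition $\beta(a)\cap Y_e\neq\emptyset$, so it is a cylinder in direction $e^*$. For the other part there are three cases.
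\begin{enumerate}[label=(\roman*)]
\item $\zeta_0=\emptyset$. Then the part is cut out by $a_{e^*}=0$. It has the factor $[1,\infty)^{Y_e}$, so it is a brick.
\item $\zeta_0\neq\emptyset$, and $\zeta_0$ is not of the form $\set{e'^*}$ for a pair $e'\subset t\cup Y_e$ with $e'\not\subset t$. By \eqref{eq:inU}, the part is cut out by $\beta(a)\cap Y_e\neq\emptyset$. It is a cylinder in direction $e^*$.
\item $\zeta_0=\set{e'^*}$ for such a pair $e'$, which is unique by Lemma~\ref{lem:design}(3). Choose $y\in e'\cap Y_e$ and split along $\set{a_y\geq T}$. Where $a_y<T$, we get a cylinder as in (ii). Where $a_y\geq T$, the condition $\beta(a)\cap Y_e\neq\emptyset$ is automatic. By \eqref{eq:inU}, membership then depends only on $a_{e^*}$ and the coordinates in $e'$. So this piece has the factor $[1,\infty)^{Y_e\setminus e'}$. It is a brick because $|Y_e\setminus e'|\geq d$. \qedhere
\end{enumerate}
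\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Take $J=U^{(\ell)}$ and $J'=(U')^{(\ell)}$, with $\ell$ as in Proposition~\ref{prop:obstruction}. The assertions about $R/J$ and $R/J'$ follow from Proposition~\ref{prop:complements} and Lemma~\ref{lem:good}.
\end{proof}

\section{Applications}

\subsection{The possible values}
We can now prove the result announced in the introduction.

\begin{theorem}\label{thm:main}
For integers $d\geq 0$ and $s\geq 1$, the following are equivalent. In each statement $I$ denotes a nonzero proper monomial ideal in some polynomial ring $S$.
\begin{enumerate}
\item There is an $I$ with $\depth S/I=d$ and $\sdepth I=s$.
\item There is an $I$ with $\sdepth S/I=d$ and $\sdepth I=s$.
\item There is an $I$ with $\dim S/I=\depth S/I=\sdepth S/I=d$ and $\sdepth I=s$.
\item $d=0$ or $s\geq 2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (3) implies (1) and (2). Each of these implies (4) by Proposition~\ref{prop:lower}. It remains to show that (4) implies (3).

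The essential case is $d\geq 1$ and $s=2$. Let $J'\subsetneq J$ be as in Theorem~\ref{thm:pair}. The exact sequence $0\to J/J'\to R/J'\to R/J\to 0$ gives $\depth J/J'\geq d$. Let $I\subset S$ and $D$ be as in Theorem~\ref{thm:transfer}. Then $\depth S/I\geq d$, and $S/I$ has a Stanley decomposition whose cones have at least $d$ variables each.

We pass to a skeleton as in \cite{HSZ}. Choose an integer $q$ larger than $D$ and larger than all exponents in the generators of $I$ and in the apexes of this decomposition. Let $I^*$ be generated by $I$ and all products of $q$-th powers of $d+1$ distinct variables. Then $\dim S/I^*\leq d$, and $\sdepth I^*\leq 2$ by Theorem~\ref{thm:transfer}(1).

Sort the monomials of $I^*\setminus I$ by the vector obtained from truncating all exponents at $q$. Each class is a cone with at least $d+1$ variables. Ordered by decreasing degree of the apex, these cones are the factors of a filtration of $I^*/I$. Hence $\depth I^*/I\geq d+1$. The exact sequence $0\to I^*/I\to S/I\to S/I^*\to 0$ now gives $\depth S/I^*\geq d$. So $S/I^*$ is Cohen--Macaulay of dimension $d$, and $\sdepth I^*=2$ by Proposition~\ref{prop:lower}.

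Let $u\KK[Z]$ be a cone of the decomposition of $S/I$. Its monomials outside $I^*$ are those in which at most $d$ variables have exponent at least $q$. Skeletons of simplices are shellable, so the subsets of $Z$ of size at most $d$ can be partitioned into intervals $[F,G]$ with $|G|=d$. To such an interval correspond the monomials of the cone with exponents at least $q$ on $F$ and less than $q$ outside $G$. They form finitely many disjoint cones with variable set $G$. Thus $\sdepth S/I^*\geq d$, and equality holds because $\dim S/I^*=d$. This proves (3) for $s=2$.

If $2\leq s\leq d+1$, take the example for the pair $(d-s+2,\,2)$ and adjoin $s-2$ variables, using \ref{F2}. If $s\geq d+1$, take the ideal generated by $2(s-d)$ of the variables of a polynomial ring in $2s-d$ variables. The maximal ideal in $m$ variables has Stanley depth $\lceil m/2\rceil$ \cite{BHKTY}, so this ideal has Stanley depth $s$ by \ref{F2}.
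\end{proof}

\subsection{Lattices and squarefree ideals}
Write $\spdim M=\dim S-\sdepth M$. By \cite{lcm}, the numbers $\spdim I$ and $\spdim S/I$ depend only on the lcm-lattice $L$ of $I$. They are denoted there by $\spdim_{\mathrm I}L$ and $\spdim_{\mathrm Q}L$, and the same convention is used for projective dimensions. Parts (1) and (3) of \cite[Conjecture~6.2]{lcm} state that $\spdim_{\mathrm I}L$ is at most $\pdim_{\mathrm I}L$ and at most $\spdim_{\mathrm Q}L-1$.

\begin{corollary}
For every $m\geq 0$ there is a finite atomistic lattice $L$ with
\[ \spdim_{\mathrm I}L-m=\pdim_{\mathrm I}L=\spdim_{\mathrm Q}L-1. \]
There is also a squarefree monomial ideal $I$ such that $S/I$ is Cohen--Macaulay and
\[ \sdepth I+m=\depth I=\sdepth S/I+1. \]
\end{corollary}
\begin{proof}
Take the ideal from Theorem~\ref{thm:main}(3) with $d=m+1$ and $s=2$. Its lcm-lattice has the first property. Polarization preserves height, projective dimension and Stanley projective dimension \cite{IKM1}, which gives the second.
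\end{proof}

\section{Further questions}

A squarefree ideal in $n$ variables has Stanley depth at least of order $\sqrt n$ \cite{FH}. So ideals as in Theorem~\ref{thm:main}, with $s$ fixed and $d$ large, cannot be squarefree. We made no attempt to keep the number of variables small, and in our examples it is enormous.

\begin{question}
What is the least number of variables in which \eqref{A} or \eqref{B} fails? How fast must this number grow with $d$ if $\depth S/I=d$ and $\sdepth I=2$?
\end{question}

Theorem~\ref{thm:main} compares $\sdepth I$ with each of the two invariants of $S/I$, but in our examples these two are equal.

\begin{question}
Does every triple $(d,d',s)$ with $d,d'\geq 1$ and $s\geq 2$ occur as $(\depth S/I,\ \sdepth S/I,\ \sdepth I)$?
\end{question}

\end{document}
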